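# Regularity of the roots of smooth polynomials with few non-real roots

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a smooth curve of real monic polynomials never has more than $\kappa$ pairs of non-real roots then, whatever the degree, its continuous roots are locally Hölder of order $1/(2\kappa+1)$ and locally of class $W^{1,p}$ for all $p<1+1/(2\kappa)$. Both exponents are optimal. More generally, we find the optimal exponents implied by a bound on the number of roots in a half-plane or a sector.

---

Two sharp theorems describe the continuous roots of a curve of monic polynomials of degree $n$ with $C^{n-1,1}$ coefficients. If all roots are real, they are locally Lipschitz. This is Bronshtein's theorem [2]; see [9] for this form of it and [11] for less regular coefficients. If nothing is assumed about the roots, they are locally Hölder of order $1/n$. Parusiński and Rainer [10] proved that they are then absolutely continuous, with derivative locally in $L^p$ for $p<n/(n-1)$.

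Many spectral problems lie between these extremes. A selfadjoint operator in a Pontryagin space with $\kappa$ negative squares has at most $\kappa$ eigenvalues in the upper half-plane. A linear Hamiltonian system with nondegenerate energy of Morse index $\kappa$ has at most $\kappa$ unstable eigenvalues. In both cases arbitrarily many eigenvalues may collide. What regularity does such a count imply?

We do not know of a place where this question is recorded as a formal problem. For polynomials the best available answer appears to be that of [10], even when only one non-real pair is allowed, and it degenerates as $n$ grows. We show that $n$ may be replaced by $2\kappa+1$ in both exponents. This number is familiar as the bound for the length of a Jordan chain of a matrix that is selfadjoint for a form with $\kappa$ negative squares [5]. That bound gives the Hölder exponent for such matrices at each single parameter value. The theorem below is uniform, controls the derivative, and uses only the count of the roots. Its constants do depend on the degree.

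Let $\Omega\subset\mathbb C$ be an open sector with arbitrary vertex and direction and with opening $\theta\in(0,\pi]$. Roots are always counted with multiplicity. Given $n\ge1$ and $\kappa\ge0$, call a pair of integers $(q,e)$ with $1\le q\le n$ *admissible* if
$$
e=1\ \text{ and }\ q\theta\le(2\kappa+1)\pi,\qquad\text{or}\qquad e=2,\ \ q\text{ is odd, and }\ q\theta\le(2\kappa+2)\pi .
$$
Let $m$ be the largest quotient $q/e$ of an admissible pair. Then $1\le m\le n$, and $m$ is nondecreasing in $n$. For a half-plane,
$$
m=\min(n,\,2\kappa+1).
$$
For narrower sectors $m$ need not be an integer: $\kappa=0$, $\theta=2\pi/3$ and $n\ge3$ give $m=3/2$. We read $m/(m-1)$ as $\infty$ if $m=1$.

**Theorem.** *Let*
$$
P(t)(z)=z^n+a_1(t)z^{n-1}+\dots+a_n(t),\qquad t\in[-2,2],
$$
*be a curve of complex polynomials, each with at most $\kappa$ roots in $\Omega$. Let $\lambda:[-2,2]\to\mathbb C$ be a continuous root, and put $F=\{t\in[-1,1]:\lambda(t)\in\overline\Omega\}$.*

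1. *Let all $a_j$ be of class $C^{k,\alpha}$, where $0<\alpha\le1$ and $s=k+\alpha\le n$. Put $\gamma=\min(1/m,\,s/n)$. Then*
$$
|\lambda(t)-\lambda(t_0)|\le C|t-t_0|^\gamma\qquad\text{for }t_0\in F,\ t\in[-2,2].
$$
2. *Let all $a_j$ be of class $C^{n-1,1}$. Then $\lambda$ is absolutely continuous on $[-1,1]$, and*
$$
\int_F|\lambda'(t)|^p\,dt\le C\qquad\text{for }1\le p<\frac m{m-1}.
$$
3. *These statements are optimal for all $n,\kappa,\theta$. The exponent $\gamma$ cannot be increased. If $m>1$, then (2) fails for $p=m/(m-1)$, even when the $a_j$ are real polynomials. If the $a_j$ are only $C^{k,\alpha}$ with $k+\alpha<n$, a continuous root with values in $\overline\Omega$ can have infinite variation.*

*The constants depend only on $n,\kappa,\theta$, on $s$ or $p$ respectively, and on a bound $B$ for the norms of the $a_j$.*

The case $\kappa=0$, $\theta=\pi$ contains Bronshtein's Lipschitz estimate, and the case $\kappa=n$ contains the result of [10]. Neither is used below.

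**Proof.** We write $C$ for large constants and $\varepsilon,\delta$ for small ones, all with the dependence just stated.

The scheme of centring, rescaling and splitting the polynomial is that of [1] and [8]. Summing local estimates over a cover of bounded overlap is the method of [10]. There the sum is controlled by the estimates of Ghisi and Gobbino [4] for radicals of the coefficients. These do not detect the location of the roots, so we use the counting argument (d) below instead.

The hypothesis on the roots enters through the following lemma. Its argument with regular polygons is a quantitative form of the classical use of Puiseux expansions for hyperbolic and stable polynomials; see [6], Section 8.7, and [3].

**Lemma.** *Let $P$ satisfy the assumptions of (1) on $[-1,1]$, and let $z_0\in\overline\Omega$ be a root of $P(0)$. There is $\varepsilon\in(0,1]$ with the following property. For every $d\in(0,1]$ there is $d'\in[d,2d]$ such that $P(t)$ has no root on the circle $|z-z_0|=d'$ whenever $|t|\le\varepsilon d^{1/\gamma}$.*

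*Proof of the lemma.* By convexity, $\Omega$ contains its translate with vertex $z_0$. Also $|z_0|\le C$. After a translation and a rotation we may therefore assume that $z_0=0$ and that each $P(t)$ has at most $\kappa$ roots in $\Gamma=\{0<\arg z<\theta\}$. Taylor's formula gives
$$
P(t)(z)=\sum_{i=0}^k\sum_{j=0}^n c_{ij}t^iz^j+O(|t|^s)\qquad(|t|\le1,\ |z|\le2),
$$
with $c_{0n}=1$ and $|c_{ij}|\le C$. For $0<d\le1$ put
$$
N(d)=\max_j|c_{0j}|d^j\ \ge\ d^n .
$$
Let $T(d)$ be the largest number $T\le d^{n/s}$ such that
$$
|c_{ij}|\,T^id^j\le N(d)\qquad\text{for all }i,j. \tag{$*$}
$$
The function $T$ is positive and continuous, and $T(1)\ge1/C$.

*Claim. $T(d)\ge d^{1/\gamma}/C$.*

The interval $(0,1]$ splits into at most $C$ intervals on each of which $N(d)=|c_{0l}|d^l$ for a fixed $l$, and one of two cases occurs. Either $T(d)=d^{n/s}$, or equality holds in $(*)$ for a fixed pair $(i,j)$ with $i\ge1$. In the second case $T(d)$ is a constant multiple of $d^\beta$, where $\beta=(l-j)/i\le n$. Call such an interval *steep* if
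$$
\beta>1/\gamma=\max(m,\,n/s).
$$
On the other intervals $T(d)d^{-1/\gamma}$ is nonincreasing in $d$. So it suffices to show that the ratio of the endpoints of a steep interval is at most $C$.

Suppose not. Then there is a sequence of curves $P$, with the same $n,\kappa,\theta,s,B$, having steep intervals that contain $[d/K,\,dK]$ with $K\to\infty$. In particular $d\to0$. We may assume that $l,i,j$ are the same throughout the sequence. Consider
$$
\frac{P(T(d)u)(dw)}{c_{0l}d^l}=\sum_{a,b}g_{ab}u^aw^b+O\!\left(\frac{T(d)^s}{d^n}\right),\qquad g_{ab}=\frac{c_{ab}T(d)^ad^b}{c_{0l}d^l},
$$
for $u=\pm1$ and bounded $w$. Here $g_{0l}=1$ and $|g_{ij}|=1$.

Applying $(*)$ at $dK$ and at $d/K$ gives
$$
|g_{ab}|\le K^{-|a\beta+b-l|}.
$$
From $T(dK)\le(dK)^{n/s}$ we get $T(d)^s/d^n\le K^{n-s\beta}\to0$. Thus a subsequence of the rescaled polynomials converges, locally uniformly in $w$, to a polynomial $G(u,w)$ containing only monomials with $a\beta+b=l$.

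Write $\beta=q/e$ in lowest terms, so that $1\le q\le n$. Then $G(u,w)=w^l\,g(u^ew^{-q})$, where $g$ is a nonconstant polynomial with $g(0)=1$. Hence there is $\zeta\ne0$ such that
$$
G(u,w)=0\qquad\text{whenever }u=\pm1\text{ and }w^q=\zeta u^e .
$$

Let $e$ be odd. Since $q\ge\beta>m$, the pair $(q,1)$ is not admissible, so $\theta>(2\kappa+1)\pi/q$. The solutions of $w^q=\zeta$ and $w^q=-\zeta$ alternate on a circle with angular spacing $\pi/q$. At least $2\kappa+1$ consecutive ones lie in $\Gamma$, and $\kappa+1$ of these belong to the same $u$.

Let $e$ be even. Then $q$ is odd and $q/2\ge\beta>m$. So $(q,2)$ is not admissible, and $\theta>(\kappa+1)\,2\pi/q$. At least $\kappa+1$ solutions of $w^q=\zeta$ lie in $\Gamma$.

In both cases one of the monic polynomials $G(\pm1,\cdot)$ has more than $\kappa$ zeros in $\Gamma$. By Hurwitz's theorem the same holds for $P(T(d))$ or $P(-T(d))$ far out in the sequence. This contradiction proves the claim.

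Now let $z_1,\dots,z_n$ be the roots of $P(0)$. Choose $d'\in[d,2d]$ at distance at least $d/(4n)$ from all $|z_\nu|$. On the circle $|z|=d'$ we have
$$
|P(0)(z)|\ge\frac1C\prod_\nu(d+|z_\nu|)\ge\frac{N(d)}C .
$$
If $0<\eta\le1$ and $|t|\le\eta T(d)$, then $(*)$ and $T(d)^s\le d^n\le N(d)$ give, on the same circle,
$$
|P(t)(z)-P(0)(z)|\le C(\eta+\eta^s)N(d).
$$
For a small fixed $\eta$, therefore, $P(t)$ has no root on the circle. Together with the claim this proves the lemma.

*Proof of (1).* Apply the lemma to $P(t_0+\cdot)$ with $z_0=\lambda(t_0)$. If $0<|t-t_0|\le\varepsilon$, take $d=(|t-t_0|/\varepsilon)^\gamma$. The continuous root cannot cross the circle, so $|\lambda(t)-\lambda(t_0)|\le2d$. If $|t-t_0|>\varepsilon$, use $|\lambda|\le C$.

*Proof of (2).* We use induction on $n$, for all $\kappa$ and $\Omega$ at once. The case $n=1$ is trivial. Let $n\ge2$. By Hölder's inequality we may take $p>1$. Put $v=-a_1/n$ and write
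$$
P(t)(z)=(z-v(t))^n+\sum_{j=2}^nb_j(t)(z-v(t))^{n-j}.
$$
After a dilation of the $z$-plane, depending only on $n$ and $B$, the functions $v$, $b_j$ and their derivatives up to order $n$ are bounded by $1$. Derivatives of order $n$ are understood almost everywhere. Define
$$
\rho(t)=\max_j|b_j(t)|^{1/j},\qquad R(t)=\max_j\ \max_{0\le i<j}|b_j^{(i)}(t)|^{1/(j-i)} .
$$
If $\rho(t)>0$, let $r(t)$ be the largest $r\le\rho(t)$ such that
$$
|b_j^{(i)}(t)|\,r^i\le\rho(t)^j\qquad\text{for all }j\text{ and }0\le i<j .
$$
Then $0<r\le\rho\le R\le1$. All roots of $P(t)$ lie within $2\rho(t)$ of $v(t)$. Conversely, if they all lie in a disc of radius $D$, then $|b_j(t)|\le CD^j$.

**(a)** *Rescaling.* Let $t_0\in[-1,1]$ and $0<h\le d\le1$. Suppose that $|b_j^{(i)}(t_0)|h^i\le d^j$ for all $j$ and $0\le i<j$. Then the coefficients of
$$
Q(u)(w)=d^{-n}P(t_0+hu)\bigl(v(t_0)+dw\bigr),\qquad|u|\le1,
$$
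have $C^{n-1,1}$ norm at most $C$.

Indeed, they are polynomials in the functions $(v(t_0+hu)-v(t_0))/d$ and $b_j(t_0+hu)/d^j$. The first function and its derivatives are bounded by $1$. The $i$-th derivative of the second is bounded by $h^i/d^j\le1$ for $j\le i\le n$, and hence by $3$ for $i<j$, by Taylor's formula.

Each $Q(u)$ has at most $\kappa$ roots in the sector $(\Omega-v(t_0))/d$. We shall use this construction with $(h,d)=(r,\rho)$ and with $(h,d)=(R,R)$.

**(b)** *There is $\delta\in(0,1/2)$ with the following property. If $t_0\in[-1,1]$ and $\rho(t_0)>0$, then $\lambda$ is absolutely continuous on $J(t_0)=\{t:|t-t_0|<\delta r(t_0)\}$, and*
$$
\int_{F\cap J(t_0)}|\lambda'|^p\le C\rho(t_0)^p\,r(t_0)^{1-p}.
$$

Take $Q$ from (a) with $(h,d)=(r(t_0),\rho(t_0))$. Then $Q(0)$ lies in the compact set of polynomials $w^n+\sum_{j\ge2}\beta_jw^{n-j}$ with $\max_j|\beta_j|=1$. Each of these has at least two distinct roots, so it is a product of two coprime monic factors of lower degree. Such a factorization extends analytically to all nearby polynomials, because the Jacobian of multiplication is the resultant (the splitting lemma, [1], 3.4).

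By compactness and (a), there is a uniform $\delta$ such that $Q(u)=Q_1(u)Q_2(u)$ for $|u|\le2\delta$. The factors are monic, coprime and of degree less than $n$, and their coefficients have $C^{n-1,1}$ norm at most $C$.

By continuity, $(\lambda(t_0+hu)-v(t_0))/d$ is a root of one fixed factor on this whole interval. That factor has at most $\kappa$ roots in the rescaled sector. Since $m$ is nondecreasing in the degree, the induction hypothesis applies to it with our $p$. Scaling back gives (b).

**(c)** *If $t_0\in F$ and $\rho(t_0)>0$, then at $t_0$*
$$
r\ge\frac RC\left(\frac\rho R\right)^m .
$$

If $\rho>R/5$, the bounds $|b_j^{(i)}|\le R^{j-i}$ give $r\ge5^{-n}\rho$, which suffices.

Let $\rho\le R/5$, and take $Q$ from (a) with $(h,d)=(R,R)$. Apply the lemma to $Q$ with $s=n$, at the root $w_0$ corresponding to $\lambda(t_0)$, and with radius $5\rho/R$. All roots of $Q(0)$ lie within $4\rho/R$ of $w_0$. Hence all roots of $Q(u)$ lie within $10\rho/R$ of $w_0$ for $|u|\le\varepsilon(\rho/R)^m$. Thus
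$$
|b_j(t)|\le C\rho^j\qquad\text{for }|t-t_0|\le\ell:=\varepsilon R(\rho/R)^m .
$$
Note that $\ell\le\rho$. On this interval $b_j$ differs from its Taylor polynomial of degree $j-1$ at $t_0$ by at most $\ell^j\le\rho^j$. So that polynomial is also bounded by $C\rho^j$. The equivalence of norms on polynomials of bounded degree gives $|b_j^{(i)}(t_0)|\ell^i\le C\rho^j$ for $i<j$. Therefore $r\ge\ell/C$.

**(d)** *Let $t_1\in[-1,1]$ with $R_1=R(t_1)>0$, and put $I(t_1)=\{t:|t-t_1|<R_1/3\}$. Then $R\le\frac32R_1$ on $I(t_1)$. For $0<y\le x$, the set*
$$
E=\{t\in I(t_1):\ x/2<\rho(t)\le x,\ \ r(t)\le y\}
$$
*can be covered by $C$ intervals of length $y$.*

For $t\in I(t_1)$ and $i<j$, Taylor's formula gives
$$
|b_j^{(i)}(t)-b_j^{(i)}(t_1)|\le\bigl(\exp(1/3)-1\bigr)R_1^{j-i}\le\tfrac12R_1^{j-i}.
$$
This proves the bound for $R$. We may assume $E\neq\emptyset$, so that $x\le3R_1$.

We first cover $E$ by $C$ intervals of length $x$. Choose $(i,j)$ attaining the maximum that defines $R(t_1)$. For a suitable $\omega$ with $|\omega|=1$, the function $f=\operatorname{Re}(\omega b_j)$ satisfies
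$$
f^{(i)}\ge\tfrac12R_1^{j-i}\ \text{ on }I(t_1),\qquad |f|\le x^j\ \text{ on }E .
$$
If $i=0$, then $R_1\le2x$, and one interval suffices. Let $i\ge1$. If $E$ contains $i+1$ points at mutual distances at least $D$, the divided difference of $f$ at these points shows that
$$
\frac{R_1^{j-i}}{2\,i!}\le\frac{(i+1)x^j}{D^i}.
$$
Since $x\le3R_1$, this forces $D\le Cx$. So $E$ lies in $i$ intervals of length $Cx$, which gives the required cover.

If $y>2^{-n-1}x$ we are done. Otherwise fix one interval $I'\subset I(t_1)$ of this cover, of length at most $x$. For $2\le l\le n$ let $S_l$ be the Taylor polynomial of $b_l$ of degree $l-1$ at a point of $I'$. Then $|b_l^{(a)}-S_l^{(a)}|\le x^{l-a}$ on $I'$ for $0\le a<l$.

Let $t\in E\cap I'$. Since $r(t)<\rho(t)$, there are $1\le a<l$ with $|b_l^{(a)}(t)|\,r(t)^a=\rho(t)^l$. Consequently
$$
|S_l^{(a)}(t)|\ge2^{-n}x^ly^{-a}-x^{l-a}\ge2^{-n-1}x^ly^{-a},\qquad|S_l(t)|\le2x^l .
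$$
In particular $S_l$ is not constant. If $\Delta$ is the distance from $t$ to its complex zeros, factoring $S_l$ shows that $\Delta^a|S_l^{(a)}(t)|\le n^a|S_l(t)|$. Hence $\Delta\le Cy$. The nonconstant $S_l$ have fewer than $n^2$ zeros altogether, and (d) follows.

**(e)** *Summation.* Put $U=\{t\in[-1,1]:\rho(t)>0\}$, and let $K\subset F\cap U$ be compact. Choose a minimal finite cover of $K$ by intervals $J(\tau_\nu)$ with $\tau_\nu\in K$. Choose another by intervals $I(t_1)$ with $t_1\in K$. In a minimal cover by intervals no point is covered more than twice. In particular the numbers $R_1$ of the second cover have sum at most $C$.

Fix one interval $I(t_1)$. For integral powers $y\le x$ of $2$, consider those $\tau_\nu\in I(t_1)$ with
$$
x/2<\rho(\tau_\nu)\le x,\qquad y/2<r(\tau_\nu)\le y .
$$
Their intervals $J(\tau_\nu)$ have length at least $\delta y$. By (d) they lie in a union of $C$ intervals of length $3y$. So there are at most $C$ of them. If there is one at all, then $x\le3R_1$, and (c) gives $y\ge R_1(x/R_1)^m/C$. Summing first over $y$ and then over $x$, we obtain
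$$
\sum_{\tau_\nu\in I(t_1)}\rho(\tau_\nu)^p\,r(\tau_\nu)^{1-p}\le CR_1\sum_{x\le3R_1}\left(\frac x{R_1}\right)^{p-m(p-1)}\le CR_1,
$$
because $p>1$ and $p-m(p-1)>0$. Now sum over the second cover and use (b). This gives $\int_K|\lambda'|^p\le C$. Exhausting $F\cap U$ by compact sets, we get
$$
\int_{F\cap U}|\lambda'|^p\le C .
$$

The same argument applies with $\kappa=n$ and a half-plane containing all roots. It shows that $\lambda'$ is integrable over all of $U$. The function $\lambda-v$ is continuous, is locally absolutely continuous on $U$, and vanishes on $[-1,1]\setminus U$. Adding over the components of $U$, we see that it is an indefinite integral of $(\lambda-v)'\,\mathbf 1_U$. So $\lambda$ is absolutely continuous, and $|\lambda'|=|v'|\le1$ almost everywhere off $U$. This completes the induction.

*Proof of (3).* Let $\Omega=\{0<\arg z<\theta\}$. Choose an admissible pair with $q/e=m$, and put
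$$
P(t)(z)=(z^q-t^e)\,z^{n-q}.
$$
If $e=1$, the roots in $\Omega$ have arguments $\nu\pi/q$ with $1\le\nu\le2\kappa$, and the parity of $\nu$ is fixed by the sign of $t$. If $e=2$, they have arguments $2\nu\pi/q$ with $1\le\nu\le\kappa$. So there are at most $\kappa$ of them.

One continuous root equals $t^{1/m}\in\overline\Omega$ for $t\ge0$. It satisfies no Hölder condition of order greater than $1/m$ at $0$. If $m>1$, its derivative is not in $L^{m/(m-1)}(0,1)$.

Now let $s=k+\alpha<n$. For $t>0$ put
$$
\varphi=\exp(-1/t),\qquad\psi=\varphi^{n/s},\qquad f=\varphi^n\sin(t^2/\psi),
$$
and extend $\varphi$ and $f$ by zero. We have $(t^2/\psi)'=(2t-n/s)/\psi$, and $|f^{(i)}|\le C_i\psi^{s-i}$ for every $i$. It follows that $f\in C^{k,\alpha}$. Indeed, for small $0<t<t'$, use the bound for $f^{(k)}$ if $t'-t\ge\psi(t')$. Otherwise $\psi(t)$ and $\psi(t')$ are comparable, and the bound for $f^{(k+1)}$ applies.

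Choose $\eta>0$ so small that for $|\xi|\le\eta$ the equation $\prod_{j=1}^n(x-j)=\xi$ has $n$ simple positive solutions $x_1(\xi)<\dots<x_n(\xi)$. Then
$$
P(t)(z)=\prod_{j=1}^n\bigl(z-j\varphi(t)\bigr)-\eta f(t)
$$
has $C^{k,\alpha}$ coefficients, and all its roots lie on the ray $[0,\infty)\subset\partial\Omega$. For $t>0$ the smallest root is $\varphi\,x_1(\eta\sin(t^2/\psi))$.

As $t\downarrow0$, consecutive extrema of the sine are a distance comparable to $\psi$ apart. Between them this root changes by an amount comparable to $\varphi=\psi^{s/n}$. So it is not Hölder of any order greater than $s/n$. Its variation is infinite, since $\int_0^1\psi^{s/n-1}\,dt=\infty$. $\square$

**Corollary.** *Each of the following functions is locally Hölder of order $1/(2\kappa+1)$ and locally of class $W^{1,p}$ for $1\le p<1+1/(2\kappa)$. In (1) and (2), $P$ is a family of monic polynomials of degree $n$ with $C^{n-1,1}$ coefficients on an open subset of a Euclidean space.*

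1. *Any continuous root of $P$, if the coefficients are real and there are never more than $\kappa$ pairs of non-real roots.*
2. *The growth rate $x\mapsto\max\bigl(0,\ \max\{\operatorname{Re}z:P(x)(z)=0\}\bigr)$, if there are never more than $\kappa$ roots with positive real part.*
3. *Any continuous curve $\lambda(t)$ of isolated eigenvalues of finite algebraic multiplicity of a smooth curve $A(t)\in L(V,X)$. Here $V\subset X$ is a continuous inclusion of complex Banach spaces. Each $A(t)$ is assumed to be symmetric for some Hermitian form on $X$ that is positive definite on a subspace of codimension at most $\kappa$. The form may depend on $t$ arbitrarily.*

**Proof.** For (1), apply the theorem on short line segments, once with the upper and once with the lower half-plane. The constants are locally uniform in the segment. This gives the Hölder estimate. The Sobolev estimate follows from Fubini's theorem and the characterization of $W^{1,p}$ by absolute continuity on lines.

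For (2), parametrize the roots continuously along each segment, say by $\lambda_1,\dots,\lambda_n$; this is possible by [7], Theorem II.5.2. By the theorem for the right half-plane, each function $\max(0,\operatorname{Re}\lambda_j)$ satisfies uniform Hölder and $W^{1,p}$ bounds. So does their maximum, and we conclude as before.

For (3), fix $t_0$ and a small circle separating $\lambda(t_0)$ from the rest of the spectrum. For $t$ near $t_0$ the corresponding Riesz projection is smooth in $t$ and has constant finite rank. The characteristic polynomial of $A(t)$ on its range therefore has smooth coefficients, and $\lambda(t)$ is a root.

Fix $t$, and let $[\cdot,\cdot]$ be the form. Within that range, let $Y$ be the sum of the generalized eigenspaces for eigenvalues in the open upper half-plane. For $x\in Y$ the quantity $[\exp(iuA(t))x,\ \exp(iuA(t))x]$ is independent of $u\in\mathbb R$ and tends to $0$ as $u\to+\infty$. Hence $[x,x]=0$ on $Y$, and so $\dim Y\le\kappa$. The same holds for the lower half-plane, and the theorem applies to both. $\square$

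## References

[1] D. Alekseevsky, A. Kriegl, M. Losik, P. W. Michor, *Choosing roots of polynomials smoothly*, Israel J. Math. **105** (1998), 203–233.

[2] M. D. Bronshtein, *Smoothness of roots of polynomials depending on parameters*, Sibirsk. Mat. Zh. **20** (1979), 493–501.

[3] J. V. Burke, M. L. Overton, *Stable perturbations of nonsymmetric matrices*, Linear Algebra Appl. **171** (1992), 249–273.

[4] M. Ghisi, M. Gobbino, *Higher order Glaeser inequalities and optimal regularity of roots of real functions*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) **12** (2013), 1001–1021.

[5] I. Gohberg, P. Lancaster, L. Rodman, *Indefinite Linear Algebra and Applications*, Birkhäuser, Basel, 2005.

[6] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, Berlin, 1983.

[7] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, Berlin, 1976.

[8] A. Kriegl, M. Losik, P. W. Michor, *Choosing roots of polynomials smoothly, II*, Israel J. Math. **139** (2004), 183–188.

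[9] A. Parusiński, A. Rainer, *A new proof of Bronshtein's theorem*, J. Hyperbolic Differ. Equ. **12** (2015), 671–688.

[10] A. Parusiński, A. Rainer, *Optimal Sobolev regularity of roots of polynomials*, Ann. Sci. Éc. Norm. Supér. (4) **51** (2018), 1343–1387.

[11] S. Wakabayashi, *Remarks on hyperbolic polynomials*, Tsukuba J. Math. **10** (1986), 17–28.
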